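# LIOUVILLE 2-HANDLEBODIES WHICH ARE NOT STEIN

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove four results about exact symplectic 4-manifolds with convex boundary. (1) There is a Liouville domain which is smoothly the 4-ball with 2-handles attached, and which cannot be deformed to a Weinstein domain or a Stein surface. (2) If a Liouville domain becomes Stein after 2-handles are attached along a stabilized Legendrian link, then it has a handle decomposition without 3- and 4-handles. (3) The fundamental group of a Liouville domain can be normally generated, but not generated, by that of its connected boundary. (4) Some hyperbolic 3-manifolds carry exactly fillable contact structures which are not Stein fillable.

## 0. INTRODUCTION

A *Liouville domain* is a compact connected 4-manifold $X$ with a 1-form $\lambda$ such that $d\lambda$ is symplectic and the vector field $Z$ defined by $\iota_Zd\lambda=\lambda$ points outward along $\partial X$. A compact Stein surface $(X,J,\varphi)$ is a Liouville domain with $\lambda=-d\varphi\circ J$. It is also a *2-handlebody*, that is, it is built from handles of index at most two. A basic question of the subject is whether the converse holds up to deformation: is every Liouville form on a 2-handlebody homotopic to a Weinstein form, or equivalently to a Stein one? See [CE] and [E2] for the problem of finding obstructions which do not come from the topology of $X$.

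Akbulut and Ozbagci [AO] used gauge theory to find minimal, simply-connected symplectic 4-manifolds with boundary which are not Stein, and Ghiggini [Gh] found strongly fillable contact manifolds with no Stein filling. The symplectic manifolds in these papers are not Liouville domains. Non-Stein Liouville domains were constructed by McDuff [Mc2], Geiges [Ge], Mitsumatsu [Mi], Bowden [Bo] and Massoni [Ma]. All the 4-dimensional examples we know of have $H_3(X;\mathbb Z/2)\neq0$, so they are not 2-handlebodies. In the other direction, Wendl [W2] proved that minimal strong fillings of planar contact manifolds deform to Stein fillings, and the examples just mentioned become Weinstein, up to symplectomorphism of completions, after taking a product with $\mathbb C$ ([EOY], see also [BC]).

We answer the question in the negative. Say that $(X,\lambda)$ is *of Stein type* if $d\lambda$ can be joined to the symplectic form of a Stein structure on $X$ by a path of symplectic forms, not necessarily exact, for which $\partial X$ is strongly convex. By Eliashberg's existence theorem [CE], a Liouville domain homotopic to a Weinstein domain is of Stein type. Our main result, Theorem 8, is that **there is a Liouville domain which is smoothly $B^4$ with 2-handles attached, and which is not of Stein type.**

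The obstruction is developed in Sections 1 and 2. The cocore of a 2-handle attached along a stabilized knot can be represented by a holomorphic plane which survives every deformation. In a Stein surface such a plane is a ribbon disk, so its exterior is a 2-handlebody. In Section 3 we construct a Liouville domain which is not a 2-handlebody, but whose fundamental group can be killed from the boundary. In Section 4 we attach handles which hide this defect from smooth topology, while the holomorphic planes still detect it. Section 5 contains an application to fillability.

Several ideas come from earlier work. Our planes imitate McDuff's exceptional spheres [Mc1], and large neighborhoods of transverse knots were used by Gay [Ga]. Christian and Menke [CM1] showed, by a different argument, that holomorphic curves detect handles attached along doubly stabilized knots. The Lagrangian annuli of Section 3 are those studied in [CLMM].

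Contact structures are positive and cooriented, and 2-handles along Legendrian knots are Weinstein handles [We].

## 1. Wide disks in Stein surfaces

Write $x+iy=\sqrt\rho\,e^{i\psi}$, and let
$$U_c=\{(\theta,x,y)\in(\mathbb R/2\pi\mathbb Z)\times\mathbb R^2:\rho\le c\}$$
carry the contact form $d\theta+\rho\,d\psi$. Let $D$ be a properly embedded symplectic disk in a Liouville domain $X$, tangent to $Z$ near its boundary. Then $\partial D$ is a transverse knot. We call $D$ *wide* if, for some $c>1$, this knot is the core of a neighborhood in $\partial X$ contactomorphic to $U_c$, in such a way that the field $\partial_x$ along the core extends to a nowhere zero normal field of $D$.

**Theorem 1.** *Let $(X,\lambda)$ be of Stein type, and let $D_1,\dots,D_n$ be disjoint wide disks in $X$. Then the exterior of $D_1\cup\dots\cup D_n$ is a 2-handlebody.*

*Proof.* Let $(Y,\xi)$ be the contact boundary and put $K_i=\partial D_i$. The neighborhoods $U_c$ are part of the data, and "disjoint" includes their disjointness. We may use the same $c>1$ for all $i$. Fix an irrational number $s$ with $1/c<s<1$.

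**Lemma 2.** *There is a nondegenerate contact form $\alpha$ for $\xi$ such that the $K_i$ are Reeb orbits of a common period $T$, and every other closed orbit has period greater than $T$. The Conley–Zehnder index of $K_i$ with respect to $\partial_x$ is $-1$.*

*Proof.* Choose a contact form $\alpha_0$ equal to $d\theta+\rho\,d\psi$ on each $U_c$. Choose $0<a<1$ so that $T=2\pi a$ is less than all periods of $\alpha_0$. Since $1/s<c$, there is a smooth positive convex function $u$ on $[0,c]$ which equals $(1-s\rho)/a$ near $0$ and equals $1$ near $c$. Let $\alpha=\alpha_0/u(\rho)$ on each $U_c$ and $\alpha=\alpha_0$ elsewhere. On $U_c$ the Reeb field is
$$(u-\rho u')\,\partial_\theta+u'\,\partial_\psi .$$
The first coefficient has derivative $-\rho u''\le0$, so it decreases from $1/a$ to $1$. Wherever it equals $1/a$, the Reeb field is $(\partial_\theta-s\partial_\psi)/a$, whose only closed orbits are the covers of the core. All other closed orbits in $U_c$ have period greater than $T$, and so do those outside the $U_c$. The linearized flow along $K_i$ rotates by $-2\pi s$, so the index is $2\lfloor-s\rfloor+1=-1$.

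Finally make $\alpha$ nondegenerate by a small perturbation away from the $K_i$. By the Arzelà–Ascoli theorem, any orbit of period at most $T$ of a sufficiently small perturbation lies close to some $K_i$, where nothing has changed. □

Let $\widehat X$ be the completion of $X$. We use the coordinate $r$ on its end for which $\lambda=e^r\alpha$, and for large $R$ we write $X_R$ for the domain bounded by $\{r=R\}$. Each $D_i$ extends along $Z$ to a symplectic plane $\widehat D_i$, which agrees with $\mathbb R\times K_i$ for large $r$.

Now complete the given deformation of $d\lambda$. Gray's theorem identifies the ends of the completions. We obtain symplectic forms $\omega_t$ on $\widehat X$, $0\le t\le1$, all equal to $d(e^r\alpha)$ outside a compact set, with $\omega_0=d\lambda$ and $\omega_1=d\lambda_1$. Here $\lambda_1=e^r\alpha$ outside a compact set, and $(\widehat X,\lambda_1)$ is the completion of a compact Stein surface $S\subset\widehat X$.

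Fix a cylindrical almost complex structure $J_\infty$ on $\mathbb R\times Y$. Thus $J_\infty$ is translation invariant, takes $\partial_r$ to the Reeb field, and restricts to a $d\alpha$-compatible structure on $\xi$.

**Lemma 3.** *There are an $\omega_1$-compatible almost complex structure $J_1$ and a function $\varphi$ on $\widehat X$ with $-d\varphi\circ J_1=\lambda_1$, such that $J_1=J_\infty$ and $\varphi=e^r$ outside a compact set.*

*Proof.* On $S$ use the Stein structure. Let $Z_1$ be the Liouville field of $\lambda_1$. Extend $\varphi$ so that $d\varphi(Z_1)>0$ outside $S$ and $\varphi=e^r$ for large $r$. Outside the interior of $S$, the plane field $\eta=\ker d\varphi\cap\ker\lambda_1$ is symplectic. Its symplectic complement is spanned by $Z_1$ and the unique vector $H$ in that complement with $d\varphi(H)=0$ and $\lambda_1(H)=d\varphi(Z_1)$. A compatible $J_1$ satisfies $-d\varphi\circ J_1=\lambda_1$ exactly when it preserves $\eta$ and $J_1Z_1=H$. This holds for the Stein structure near $\partial S$ and for $J_\infty$ near infinity. So it is enough to interpolate between compatible complex structures on $\eta$. □

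Choose an $\omega_0$-compatible $J_0$, equal to $J_\infty$ near infinity, which makes all the $\widehat D_i$ holomorphic. Each $\widehat D_i$ is then a finite energy plane asymptotic to $K_i$. Its normal bundle $N$ has relative Chern number zero with respect to $\partial_x$, so its Fredholm index is
$$\chi(\mathbb C)+2c_1(N)+CZ(K_i)=1+0-1=0 .$$
Join $J_0$ to $J_1$ by a generic path of $\omega_t$-compatible structures $J_t$, all equal to $J_\infty$ outside the interior of some $X_{R_0}$. We use the following standard facts.

(a) In a connected family of finite energy planes asymptotic to a simply covered orbit, if one plane is embedded then all are. The intersection number of two planes with distinct simply covered asymptotic orbits is constant in families, and vanishes only if they are disjoint [S].

(b) An immersed plane of index $0$, whose asymptotic orbit has odd Conley–Zehnder index, is Fredholm regular [W1].

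(c) A finite energy plane in $(\mathbb R\times Y,J_\infty)$ has index at least $1$ [HWZ].

(d) Since the path is generic, a somewhere injective $J_t$-curve with $0<t<1$ which meets the interior of $X_{R_0}$ has index at least $-1$.

Consider the pairs $(t,C)$, where $C$ is an unparametrized finite energy $J_t$-plane asymptotic to $K_i$. Let $\mathcal M_i$ be the connected component of $(0,\widehat D_i)$ in this space. By (a) and (b), its planes are embedded and regular of index $0$. Hence $\mathcal M_i\to[0,1]$ is a local diffeomorphism.

We claim that $\mathcal M_i$ is compact. Its planes lie in one relative homology class, so their energy is bounded. By [BEHWZ], any sequence has a subsequence converging to a stable $J_t$-holomorphic building of genus zero with one positive end, at $K_i$.

Suppose this building has a level in $\mathbb R\times Y$. The top level is not a trivial cylinder, so it has positive $d\alpha$-area. By Stokes' theorem its negative ends have total period less than $T$, and by Lemma 2 there are none. The whole building is then a plane of index $0$ in $\mathbb R\times Y$, contradicting (c).

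So the limit is a plane $C$ in $\widehat X$, possibly with sphere bubbles. There are no bubbles if $t=0$ or $1$, since $\omega_t$ is then exact. For $0<t<1$, every nonconstant sphere meets the interior of $X_{R_0}$. It has $c_1\ge1$ by (d), applied to the underlying simple sphere. A bubble would therefore force $\operatorname{ind}C\le-2$. But $C$ is somewhere injective because $K_i$ is simply covered, so this contradicts (c) or (d). The claim follows.

Thus $\mathcal M_i$ is a single path of embedded planes $C_{i,t}$, $0\le t\le1$, with $C_{i,0}=\widehat D_i$. By (a), the planes $C_{1,t},\dots,C_{n,t}$ are disjoint for each $t$. They approach the cylinders over the $K_i$ uniformly in $t$. Hence for large $R$ their intersections with $X_R$ form an isotopy of properly embedded disks. The exterior in the theorem is therefore diffeomorphic to the exterior of
$$C=X_R\cap\textstyle\bigcup_iC_{i,1}$$
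in $X_R$.

By Lemma 3, $\varphi$ is strictly $J_1$-convex, and $\partial X_R$ is its regular maximal level. After a $C^2$-small perturbation in the interior, $\varphi$ and $\varphi|_C$ are Morse and $\varphi$ has no critical point on $C$. The Hessian of $\varphi$ at a critical point has positive trace on every complex line, so its index is at most two. The function $\varphi|_C$ is strictly subharmonic, so its critical points have index at most one. The exterior of $C$ has a $k$-handle for each critical point of $\varphi$ of index $k$, and a $(k+1)$-handle for each critical point of $\varphi|_C$ of index $k$ (the argument in [GS, §6.2] is local). Hence it is a 2-handlebody. □

## 2. Handles along stabilized links

Call a Legendrian link *stabilized* if it is obtained from another Legendrian link by stabilizing every component once, with either sign, inside disjoint standard neighborhoods.

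**Theorem 4.** *Let $X$ be obtained from a Liouville domain $X'$ by attaching 2-handles along a stabilized link. If $X$ is of Stein type, then $X'$ is a 2-handlebody. In particular $\partial X'$ is connected and $\pi_1(\partial X')\to\pi_1(X')$ is onto.*

*Proof.* The exterior of the cocores is diffeomorphic to $X'$. So the first assertion follows from Theorem 1 and the lemma below, applied in disjoint neighborhoods of the components. The second holds because a 2-handlebody is built on its boundary from handles of index at least two. □

**Lemma 5.** *Let $\Lambda$ be a stabilization of $\Lambda_0$ inside a standard neighborhood $N(\Lambda_0)$. The cocore of the 2-handle attached along $\Lambda$ is isotopic to a wide disk. Its neighborhood $U_c$ lies in the solid torus $V$ obtained from $N(\Lambda_0)$ by the surgery.*

*Proof.* The handle is a rotationally symmetric region in $\mathbb R^2_q\times\mathbb R^2_p$ with
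$$\lambda=2p\cdot dq+q\cdot dp,\qquad Z=2p\,\partial_p-q\,\partial_q .$$
The cocore is $\{q=0\}$, and its boundary is a Legendrian knot $\Lambda^*$. Let $(R,\vartheta)$ be polar coordinates for $p$. Choose a small positive function $f(R)$ which is constant near $0$, is a multiple of $R^{-3/2}$ outside a small interval, and satisfies $(R^2f)'>0$ for $R>0$. Put
$$D_\pm=\{q=\pm f(R)\,(p_2,-p_1)\}.$$
Then $\lambda|_{D_\pm}=\pm R^2f\,d\vartheta$. So $D_\pm$ are symplectic disks, isotopic to the cocore and tangent to $Z$ near the boundary. The annulus in $\partial X$ where $q$ is a small multiple of $(p_2,-p_1)$ is tangent to $\xi$ along $\Lambda^*$. Hence $\partial D_+$ and $\partial D_-$ are the positive transverse push-offs of $\Lambda^*$ for its two orientations. We show that one of these two disks is wide.

Let $\mu$ and $\ell$ be the meridian and contact longitude of $\Lambda$. The dividing curves of $\partial N(\Lambda_0)$ have class $\ell+\mu$. The meridian of $V$ is $m=\mu-\ell$, and the longitude of $\Lambda^*$ given by a parallel cocore is $l=\mu$. The bases $(m,l)$ and $(\mu,\ell)$ have the same orientation. The region
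$$V\setminus N(\Lambda^*)=N(\Lambda_0)\setminus N(\Lambda)$$
is a basic slice, whose inner and outer dividing curves have classes
$$\ell=l-m\qquad\text{and}\qquad\ell+\mu=2l-m .$$

In the model $U_3$, let $l$ and $m$ be the $\theta$-circle and the $\psi$-circle. The characteristic leaves of the tori $\rho=1$ and $\rho=2$ have classes $l-m$ and $2l-m$. Perturb these tori slightly to convex tori with two dividing curves each, keeping the leaf
$$L=\{\rho=1,\ \psi=-\theta\}$$
on the first. They bound solid tori $N_0\subset V_0$. The region $V_0\setminus N_0$ is a basic slice, and $U_{3/2}\subset V_0$.

By [H], there are exactly two basic slices with these boundary data, distinguished by the sign of the relative Euler class. The map $(\theta,\psi)\mapsto(-\theta,-\psi)$ interchanges them. Also, a solid torus with two longitudinal dividing curves has a unique tight structure. So, after adjusting the characteristic foliations by Giroux flexibility, there is a contactomorphism
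$$(V,N(\Lambda^*))\to(V_0,N_0)$$
taking $(m,l)$ to $\pm(m,l)$.

The curve $L$ lies on the boundary of the standard neighborhood $N_0$ and misses the dividing set, so it is Legendrian isotopic to the image of $\Lambda^*$. Orient $L$ by $\theta$. Its positive transverse push-off is $\{\rho=1-\varepsilon,\ \psi=-\theta\}$, and letting $\rho$ decrease to $0$ is a transverse isotopy to the core of $U_{3/2}$. Transverse isotopies extend to contact isotopies. Hence one of the knots $\partial D_\pm$ is the core of a copy of $U_{3/2}$ in $V$, in which $\partial_x$ gives the framing $l$. This is the framing which extends over the disk. □

*Remark* 1. For an arbitrary 2-handle the same argument only gives neighborhoods $U_c$ with $c<1$. The stabilization is what allows $s<1$ in Lemma 2, and hence planes of index $0$.

## 3. Luttinger surgery and the fundamental group of the boundary

Theorem 4 says nothing new when $H_3(X';\mathbb Z/2)\ne0$, since this group survives the attachment of 2-handles. We need a different kind of example.

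**Theorem 6.** *There is a Liouville domain $X_1$ with connected boundary such that the image of $\pi_1(\partial X_1)$ is a proper subgroup of $\pi_1(X_1)$ whose normal closure is the whole group.*

*Proof.* We start with the torus bundle domain of [Ge] and [Mi]. The matrix $A=\begin{pmatrix}3&2\\1&1\end{pmatrix}$ has positive eigenvalues $\nu^{\pm1}$. It has two fixed points on $T^2$, since $|\det(A-I)|=2$. In linear coordinates along its eigendirections, its cotangent lift is
$$(x,y,p_x,p_y)\mapsto(\nu x,\ \nu^{-1}y,\ \nu^{-1}p_x,\ \nu p_y),$$
and this preserves $\lambda=p_x\,dx+p_y\,dy$. Put $\sigma=p_xp_y$ and
$$W=\{p_y>0,\ |\sigma|\le1\}/\langle A\rangle\ \cong\ M\times[-1,1],$$
where $M$ is the mapping torus of $A$. The Liouville field satisfies $d\sigma(Z)=2\sigma$. So $W$ is a Liouville domain with two boundary components $M_\pm=\{\sigma=\pm1\}$. The cotangent fibers over the two fixed points give disjoint annuli $C_1,C_2\subset W$ on which $\lambda$ vanishes. Each has one Legendrian boundary circle in $M_+$ and one in $M_-$.

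Along the two circles of $\partial C_i$ attach a symplectic round 1-handle $H_i\cong S^1\times D^1\times D^2$ ([Ad], [Av]). In coordinates $\theta\in S^1$, $v\in D^1$ and $(p,w)\in D^2$, its Liouville form is
$$p\,d\theta+2w\,dv+v\,dw .$$
The core annulus $\{p=w=0\}$ and $C_i$ are both tangent to the Liouville field. They join smoothly to a closed surface $L_i$ on which $\lambda$ vanishes. A standard Legendrian neighborhood has a strict contactomorphism reversing its core, so we can choose the attaching maps to make $L_i$ a torus. Let
$$X_0=W\cup H_1\cup H_2 .$$
Its boundary is connected. It consists of $M_+$ and $M_-$, each with two solid tori removed, joined by two copies of $T^2\times I$.

Collapsing $W$ to a point and projecting each $H_i$ to $D^1$ gives a map from $X_0$ to a wedge of two circles. Orient both circles from $M_+$ to $M_-$, and take a base point in $M_+\cap\partial X_0$. We get a surjection
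$$g:\pi_1(X_0)\to\langle t_1,t_2\rangle$$
onto a free group. By van Kampen's theorem, $\ker g$ is normally generated by $\pi_1(W)$, and so by loops in $M_+\cap\partial X_0$. By the description of the boundary, the image of $\pi_1(\partial X_0)$ under $g$ is the cyclic group generated by $t_1t_2^{-1}$.

Choose a simple closed curve $b_i\subset L_i$ running once over $H_i$. Then $g(b_i)$ is conjugate to $t_i$. We perform Luttinger surgery ([L], [ADK]) on $L_i$ along $b_i$, with coefficients $k_1=2$ and $k_2=3$. We recall the construction in order to check exactness.

Identify a neighborhood of $L_i$ symplectically with $(\mathbb R^2/\mathbb Z^2)_q\times[-\delta,\delta]^2_p$, so that $b_i$ is the $q_1$-circle. Since $\lambda|_{L_i}=0$, we may assume $\lambda=p\cdot dq$ there, after adding an exact form supported in the interior of $X_0$. Let $\chi$ be a smooth function equal to $0$ on $(-\infty,-\delta/3]$ and to $1$ on $[\delta/3,\infty)$, with $\chi'$ even. Remove $T^2\times(-\delta/2,\delta/2)^2$, and glue the neighborhood back along the overlap by
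$$\Phi(q,p)=\begin{cases}(q_1+k_i\chi(p_1),\,q_2,\,p)&\text{if }p_2\ge\delta/2,\\(q,p)&\text{otherwise.}\end{cases}$$
Then $\Phi^*\lambda-\lambda=dF$, where $F=k_i\int_{-\delta}^{p_1}\tau\chi'(\tau)\,d\tau$ for $p_2\ge\delta/2$ and $F=0$ otherwise. The function $F$ is smooth on the overlap because $\chi'$ is even. Extending $F$ over the reglued piece, we obtain a global primitive. So the two surgeries produce a Liouville domain $X_1$ with $\partial X_1=\partial X_0$.

Let $\mu_i$ be a meridian of $L_i$. With suitable orientations,
$$\pi_1(X_1)=\pi_1\big(X_0\setminus(L_1\cup L_2)\big)\big/\langle\!\langle\mu_1b_1^2,\ \mu_2b_2^3\rangle\!\rangle .$$
Since the $\mu_i$ are trivial in $X_0$, the map $g$ induces a surjection
$$\pi_1(X_1)\to\langle t_1,t_2\mid t_1^2,\ t_2^3\rangle=\mathbb Z/2*\mathbb Z/3 .$$
The image of $\pi_1(\partial X_1)$ in this nonabelian group is cyclic. So $\pi_1(\partial X_1)\to\pi_1(X_1)$ is not onto.

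Now kill all loops in the boundary. The disk $\{\theta=0,v=0\}\subset H_i$ meets $L_i$ once, so $\mu_i$ is freely homotopic into $\partial X_0$ in the complement of the tori. Hence the $\mu_i$ die, and then so does $\ker g$. What is left is
$$\langle t_1,t_2\mid t_1t_2^{-1},\ t_1^2,\ t_2^3\rangle=1 .$$
□

## 4. Non-Stein Liouville forms on 2-handlebodies

Theorems 4 and 6 already give a simply-connected Liouville domain with connected boundary which is not of Stein type. It remains to remove its 3-handles. Let $P$ be obtained from $B^4$ by attaching 2-handles along three Legendrian push-offs of a Legendrian unknot. The attaching circles are parallel circles $S^1\times\{z_j\}$ in a solid torus $S^1\times D^2$, each with framing $-1$ relative to the product framing. Below, $\natural$ denotes boundary connected sum.

**Proposition 7.** *Let $X$ be a compact, oriented, simply-connected smooth 4-manifold with nonempty connected boundary. Then $X\natural kP$ is a 2-handlebody for some $k$.*

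*Proof.* Build $X$ upside down on $Y=\partial X$, with no 0-handles and one 4-handle. We must cancel the 1-handles of this decomposition. If there are $m$ of them, the level above them is $Y_1=Y\#m(S^1\times S^2)$.

Choose a link $\gamma=\gamma_1\cup\dots\cup\gamma_m$ in $Y_1$, where $\gamma_j$ runs once over the $j$-th 1-handle and over no other. Since $\pi_1(X)=1$, the attaching circles of the 2-handles normally generate $\pi_1(Y_1)$. Introduce $m$ cancelling pairs of 2- and 3-handles. By sliding the new 2-handles over the old ones, we can make their attaching link $R$ homotopic to $\gamma$ in $Y_1$. Then some finite number $k$ of crossing changes, performed in disjoint balls, turns $R$ into a link isotopic to $\gamma$. We show that each summand $P$ lets us make one of these crossing changes by handle slides.

The handles of the $k$ summands are attached in $k$ small balls of $Y$, which we choose away from all of the above. Upside down, $X\natural kP$ is built on $Y\#k\,\partial P$ from the same handles as before, together with three dual 2-handles for each summand.

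Consider one summand. Each of its surgery slopes meets a circle $S^1\times\{z\}$ once. So the surgered solid torus is again a circle bundle over $D^2$, and we write it as $S^1\times D^2$. The dual handles are attached along three fibers $c_j=S^1\times\{z_j\}$. Their framing curves are the old meridians, which also meet a fiber once. Hence their framings are $\pm1$ relative to the product framing. Place $z_1,z_2,z_3$ in this order on a segment, and concentrate the twisting of the framings near $\theta=\pi$, where $\theta$ is the coordinate on $S^1$.

Take one framed push-off of each of $c_1$ and $c_3$, and two of $c_2$, on opposite sides of it. Near $\theta=0$, join the push-off of $c_1$ to the adjacent push-off of $c_2$ by a short band in $S^1\times[z_1,z_2]$, and call the resulting curve $\beta_1$. Join the other two push-offs in the same way to get $\beta_2$. Both curves miss the disk $\{\theta=0\}$, so they lie in a ball. If the $c_j$ are ignored, they are two rectangles whose adjacent long sides make one full twist around each other. Thus $\beta_1\cup\beta_2$ is a Hopf link in a ball.

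Let two thin bands leave short sides of $\beta_1$ and $\beta_2$, perpendicularly to the annulus $S^1\times[z_1,z_3]$, and run side by side to a crossing of $R$. Attach one band to each strand of the crossing. The band sum of $R$ with $\beta_1$ and $\beta_2$ is the result of four handle slides, over $c_1$, $c_2$, $c_2$ and $c_3$. If we ignore all attaching circles other than $R$, we can pull the Hopf link back along the bands to the crossing, where it becomes a clasp between the two strands. A half twist in one band changes the sign of the clasp. So, for a suitable choice of bands, the isotopy class of $R$ is altered by exactly the required crossing change.

After using all $k$ summands, $R$ is isotopic to $\gamma$ in $Y_1\#k\,\partial P$. Carry the other attaching circles along by an ambient isotopy. The 2-handles attached along $R$ now cancel all the 1-handles. Turning the decomposition over, we get one 0-handle together with 1- and 2-handles. □

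**Theorem 8.** *There is a Liouville domain $(X,\lambda)$ which is diffeomorphic to $B^4$ with 2-handles attached, and which is not of Stein type. In particular $\lambda$ is not homotopic, through Liouville forms, to a Weinstein form.*

*Proof.* Let $X_1$ be as in Theorem 6. Choose a stabilized Legendrian link $\Lambda\subset\partial X_1$ whose components normally generate $\pi_1(\partial X_1)$. Attaching 2-handles along $\Lambda$ gives a simply-connected Liouville domain $X_2$ with connected boundary. By Proposition 7, $X_3=X_2\natural kP$ is a 2-handlebody for some $k$.

The summands $P$ can be added by attaching Weinstein handles in Darboux balls of $\partial X_1$, away from the neighborhoods in which $\Lambda$ was stabilized. So $X_3$ is obtained from the Liouville domain
$$X'=X_1\natural kP$$
by attaching 2-handles along $\Lambda$.

Fix a decomposition of $X_3$ with one 0-handle and with 1- and 2-handles only. Choose a link $\Lambda'\subset\partial X_3$ with one component for each 1-handle, running once over that handle and over no other. Attaching 2-handles along $\Lambda'$, with any framings, cancels all the 1-handles. We can isotope $\Lambda'$ off the surgered solid tori around $\Lambda$, make it Legendrian in their complement, and stabilize it. Then $\Lambda\cup\Lambda'$ is a stabilized link in $\partial X'$. Let $X$ be the Liouville domain obtained by attaching 2-handles along it. Smoothly, $X$ is $B^4$ with 2-handles attached.

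Since $P$ is simply-connected, $\pi_1(X')=\pi_1(X_1)$, and the images of $\pi_1(\partial X')$ and $\pi_1(\partial X_1)$ in this group agree. By Theorem 6 this image is a proper subgroup. By Theorem 4, $X$ is not of Stein type. □

*Remark* 2. The interior of $X$ is homeomorphic to a Stein surface by [Go], and $\widehat X\times\mathbb C$ is symplectomorphic to a Weinstein manifold by [EOY].

*Remark* 3. Theorem 8 concerns the deformation class of the compact domain $(X,d\lambda)$. We do not know whether some unrelated symplectic form on $X$ is Stein, or whether the open manifold $\widehat X$ is symplectomorphic to a Stein manifold. We also do not know whether there is a contractible example.

## 5. Exact fillings of some hyperbolic manifolds

The exactly fillable contact manifolds without Stein fillings found in [Bo] are connected sums. Theorem 4 turns them into irreducible examples. We use the following three results, which were not needed above.

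(i) There are closed connected contact 3-manifolds $M_1$ and $M_2$ such that $M_1\#M_2$ is exactly fillable and $M_1$ is not [Bo].

(ii) An exact filling of a contact connected sum $M_1\#M_2$ is obtained by attaching a 1-handle to an exact filling, connected or not, of $M_1\sqcup M_2$ ([E1], see also [CM2]).

(iii) Let $Y$ be obtained from $Y'$ by Legendrian surgery on a knot which has been stabilized both positively and negatively. Up to deformation, every exact filling of $Y$ is obtained from an exact filling of $Y'$ by attaching a 2-handle along that knot [CM1].

**Theorem 9.** *There are closed hyperbolic 3-manifolds with contact structures which are exactly fillable but not Stein fillable.*

*Proof.* Take $M_1$ and $M_2$ as in (i). By [My], $M_1\#M_2$ contains a knot with hyperbolic complement. Make it Legendrian and stabilize it many times with both signs. Legendrian surgery gives an exactly fillable contact manifold $Y$, which is hyperbolic by Thurston's Dehn surgery theorem.

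Suppose $Y$ has a Stein filling. By (iii) and Theorem 4, $M_1\#M_2$ has an exact filling $X'$ which is a 2-handlebody. By (ii), removing a 1-handle from $X'$ gives an exact filling $X''$ of $M_1\sqcup M_2$, with $H_3(X'')=H_3(X')=0$. A compact connected oriented 4-manifold with two boundary components has $H_3\neq0$. So $X''$ is disconnected, and one of its components is an exact filling of $M_1$. This contradicts (i). □
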